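\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\dimH}{\dim_{\rm H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}
\title[Large coefficients in Cantor sets]{Continued fractions with large coefficients and dimension drop in missing-digit Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a missing-digit set of dimension $\sigma$, for instance the middle-third Cantor set. We prove a transference principle: a set of dimension $\theta$, defined by regular restrictions on the continued fraction coefficients, meets $C$ in dimension $\max\{\sigma+\theta-1,0\}$. The coefficients may grow at any rate compatible with irrationality exponent two. We do not assume that $\sigma$ or $\theta$ is close to one, and neither set is translated or perturbed.

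As applications, we find the exact dimension in $C$ of the sets of Fang, Moreira and Zhang in this range, and we locate and fill the Liao--Rams dimension gap inside $C$. The points of the middle-third Cantor set with irrationality exponent two and coefficients tending to infinity form a set of dimension $\log2/\log3-1/2$. That Cantor set also contains numbers whose coefficients grow doubly exponentially.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Backgrounds}
For $x\in\mathbb I:=[0,1)\setminus\mathbb Q$, let $a_n(x)$ be the coefficients of its continued fraction and $q_n(x)$ the denominators of its convergents. Forcing the coefficients to grow lowers the dimension. Bounded coefficients give dimension $1$ (Jarn\'ik \cite{Ja}), while $a_n\to\infty$ gives $1/2$ (Good \cite{Go}). For $\psi\to\infty$, the set
\[
\widehat A(\psi):=\{x\in\mathbb I: a_n(x)\ge\psi(n)\text{ for all large }n\}
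\]
keeps dimension $1/2$ if $\log\log\psi(n)=o(n)$ (Hirst \cite{Hi}), and has dimension $1/(\tau+1)$ if $\psi(n)=e^{\tau^n}$ ({\L}uczak \cite{Lu}). Liao and Rams \cite{LR} showed that the dimension of
\[
S(\varphi):=\{x\in\mathbb I: (a_1(x)+\dots+a_n(x))/\varphi(n)\to1\}
\]
for $\varphi(n)=\exp(n^r)$ jumps from $1$ to $1/2$ at $r=1/2$.

Fang, Moreira and Zhang \cite{FMZ}, extending work of Wang and Wu \cite{WW}, explained these drops with one model. Given positions $n_1<n_2<\cdots$ and numbers $s_k,t_k\to\infty$, put
\begin{gather*}
E_L:=\{x\in\mathbb I: s_k<a_{n_k}(x)\le s_k+t_k\text{ for all large }k\},\\
E:=\{x\in E_L:\text{ the remaining coefficients are bounded}\}.
\end{gather*}
Their hypotheses (H1)--(H3) are that $n_k/k\to\infty$, that $\log s_k/\log t_k\to1$, and that the limits $\alpha:=\lim n_k^{-1}\sum_{j\le k}\log s_j$ and $\beta:=\lim n_k^{-1}\log s_k$ exist. Let
\[
\mathrm P(\theta):=\lim_{n\to\infty}\frac1n\log\sum_{a_1,\dots,a_n}q_n(a_1,\dots,a_n)^{-2\theta}.
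\]
They proved that $\dimH E$ solves $\mathrm P(\theta)=(2\alpha-\beta)\theta-(\alpha-\beta)$ when $\alpha<\infty$. When $\alpha=\infty$ it equals $1/(2+\xi)$, where $\xi:=\limsup\log s_{k+1}/\sum_{j\le k}\log s_j$.

Mahler \cite{Ma} asked how well the points of the Cantor set can be approximated by rationals. We ask what becomes of the above theory on such a set. Throughout, $b\ge3$, the set $\cD\subsetneq\{0,\dots,b-1\}$ has at least two elements, and
\[
C:=\Big\{\sum_{i\ge1}d_ib^{-i}:d_i\in\cD\Big\},\qquad \sigma:=\dimH C=\log_b\#\cD .
\]

The behaviour of typical points of $C$ is now well understood; see Einsiedler, Fishman and Shapira \cite{EFS} and the Khintchine theorem of B\'enard, He and Zhang \cite{BHZ}. Badly approximable numbers have full dimension in $C$ (Kleinbock and Weiss \cite{KW}). For other exceptional sets one expects codimensions to add. He and Liao \cite{HL} confirmed this for numbers approximable to an order slightly above two, a case of a conjecture of Bugeaud and Durand \cite{BuD}. These results concern sets of small codimension, whereas Good's set has codimension $1/2$.

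Intersection theory gives other partial answers. Shmerkin \cite{Sh} and Wu \cite{Wu} proved Furstenberg's upper bound for sets invariant under multiplicatively independent bases; see also \cite{Au,SU}. Moreira and Yoccoz \cite{MY} obtained stable intersections for generic pairs of regular Cantor sets. Algom, Rodriguez Hertz and Wang \cite{ARW} proved absolute continuity of convolutions with a nonlinear self-conformal factor, which concerns almost every translate. In our problem the relative position of the two sets is fixed, the restrictions must hold at every large index, and the coefficients are unbounded. In particular, Good's set carries no invariant probability measure.

\subsection{Statements of the main results}
For a word $v=(a_1,\dots,a_k)$ of positive integers, let $q(v)$ be its continuant and put
\[
\phi_v(y):=[a_1,\dots,a_{k-1},a_k+y],\qquad \|v\|:=2\log_bq(v).
\]
We call $\|v\|$ the \emph{size} of $v$. The cylinder $\phi_v([0,1])$ has length comparable to $b^{-\|v\|}$. We need one notion for upper bounds and one for lower bounds.

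Given $F\subset\mathbb I$, let $\mathcal L_N$ consist of all subwords (of consecutive letters) of the words $a_1(x)\cdots a_{k+1}(x)$, where $x\in F$ and $\|a_1(x)\cdots a_k(x)\|\le N$. We say that $F$ is \emph{$\theta$-thin} if the letters occurring in $\mathcal L_N$ are at most $b^{o(N)}$ and, for each fixed $d>0$,
\[
\#\{v\in\mathcal L_N:\|v\|\le dN\}\le b^{\theta dN+o(N)} .
\]

A \emph{block system} is a sequence $\cB_1,\cB_2,\dots$ of finite nonempty sets of nonempty words, the words in each $\cB_l$ having a common number of letters. Its \emph{limit set} $K$ consists of the numbers with expansion $v_1v_2\cdots$, where $v_l\in\cB_l$. The system is \emph{$(\theta,c)$-regular} if there are $0=T_0\le T_1\le\cdots\to\infty$ such that, for all large $l$ and all $v\in\cB_1\cdots\cB_l$,
\[
\big|\|v\|-T_l\big|\le cT_l,\qquad \big|\log_b\#(\cB_1\cdots\cB_l)-\theta T_l\big|\le cT_l,\qquad T_{l+1}\le(1+c)T_l .
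\]

\begin{thmx}\label{A}
Let $0<\theta\le1$ and $h:=\sigma+\theta-1$.
\begin{enumerate}
\item[(i)] If $F$ is $\theta$-thin, then the upper box dimension of $C\cap F$ is at most $\max\{h,0\}$.
\item[(ii)] Suppose $h>0$. For each $\eps>0$ there is $c>0$ such that the limit set $K$ of every $(\theta,c)$-regular block system satisfies
\[
\dimH\big(C\cap\phi_v(K)\big)\ge h-\eps
\]
for some word $v$ with exactly $k_0$ letters. Here $k_0$ depends only on $C$.
\end{enumerate}
\end{thmx}

An initial word is needed in (ii), since $K$ could lie in a gap of $C$. Because its length is known in advance, we can prescribe coefficients at exact positions.

\subsection{Applications to coefficients and their sums}
The first application transfers the dimension formula of \cite{FMZ} to $C$.

\begin{thmx}\label{B}
Assume {\rm(H1)--(H3)}, and suppose that either $\alpha<\infty$ and $\beta=0$, or $\alpha=\infty$ and $\xi=0$. Then
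\[
\dimH(C\cap E)=\max\{\sigma+\theta-1,0\},
\]
where $\theta$ solves $\mathrm P(\theta)=(2\theta-1)\alpha$ in the first case and $\theta=1/2$ in the second.
\end{thmx}

Let $\mathbb I_2:=\{x\in\mathbb I:\log a_{n+1}(x)=o(\log q_n(x))\}$ be the set of numbers with irrationality exponent two. The next result gives the theorems of Good, Hirst and Jarn\'ik on $C$.

\begin{thmx}\label{C}
\begin{enumerate}
\item[(i)] If $\psi(n)\to\infty$ and $\log\log\psi(n)=o(n)$, then both $C\cap\mathbb I_2\cap\widehat A(\psi)$ and $\{x\in C\cap\mathbb I_2:a_n(x)\to\infty\}$ have Hausdorff dimension $\max\{\sigma-1/2,0\}$.
\item[(ii)] If $\sigma>1/2$ and $\eps>0$, there is $\tau>1$ such that
\[
\dimH\{x\in C\cap\mathbb I: a_n(x)\ge e^{\tau^n}\text{ for all large }n\}\ge\sigma-\tfrac12-\eps .
\]
\item[(iii)] Let $\cA\subset\mathbb N$ be finite with $\#\cA\ge2$, and let $F_\cA$ be the set of numbers with all coefficients in $\cA$. Then
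\[
\dimH\{x\in C\cap\mathbb I:a_n(x)\in\cA\text{ for all large }n\}=\max\{\sigma+\dimH F_\cA-1,0\}.
\]
\end{enumerate}
\end{thmx}

The last application shows that the Liao--Rams jump occurs in every $C$ at the same exponent, and that all intermediate dimensions are attained.

\begin{thmx}\label{D}
\begin{enumerate}
\item[(i)] For $\varphi(n)=\exp(n^r)$,
\[
\dimH(C\cap S(\varphi))=\begin{cases}\sigma,&0<r<1/2,\\ \max\{\sigma-1/2,0\},&r\ge1/2.\end{cases}
\]
\item[(ii)] For $\varphi(n)=\exp(c\lfloor\sqrt n\rfloor)$ with $c>0$, we have $\dimH(C\cap S(\varphi))=\max\{\sigma+\theta-1,0\}$, where $\mathrm P(\theta)=c(\theta-1/2)$.
\end{enumerate}
\end{thmx}

\begin{remark}
The extra hypothesis of Theorem \ref{B} says that $E\subset\mathbb I_2$. Outside $\mathbb I_2$, codimensions need not add. Suppose $0\in\cD$ and $\sigma<1/2$. For large $B$, the set where $a_n\ge B^n$ infinitely often has dimension less than $1-\sigma$ \cite{WW}. It nevertheless meets $C$ in positive dimension, because it contains the points with sufficiently long runs of the digit $0$ (see \cite{LSV}). Upper bounds for very well approximable points belong with the conjecture of \cite{BuD}, and we prove none here. In particular, for the whole of Good's set in $C$ we obtain only the lower bound $\sigma-1/2$.
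\end{remark}

\subsection{Structure of the paper}
We follow the position, slope and curvature of a continued fraction cylinder relative to the $b$-adic grid of the same scale. This renormalisation, familiar from \cite{MY}, is set up in Section 2.

Section 3 proves the upper bound by showing that position and slope have almost full entropy at \emph{most} scales. Averaging entropy over scales comes from \cite{HS,Wu,Au}, and the exponential sum argument follows Bourgain and Dyatlov \cite{BD}.

For the lower bound most scales are not enough, since an intersection can disappear at a single scale. Section 4 obtains large entropy at a \emph{prescribed} scale. The idea is that old coefficients keep moving into finer digits of the curvature, and this information can be lost only by filling the digits of the slope and the position. The applications are proved in Section 5.

\section{Preliminaries}

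\subsection{Continued fractions}
Write $\bar v$ for the reversal of $v=(a_1,\dots,a_k)$. We have $q(\bar v)=q(v)$ and $q(u)q(v)\le q(uv)\le2q(u)q(v)$. For $z,y\in[0,1]$ put
\[
Q(z,v,y):=(z,1)\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\cdots\begin{pmatrix}0&1\\1&a_k\end{pmatrix}\begin{pmatrix}y\\1\end{pmatrix}.
\]
Then $q(v)\le Q\le4q(v)$, and $\log Q$ is $1$-Lipschitz in each of $z$ and $y$. Multiplying matrices and taking determinants gives
\begin{gather}
Q(z,uvu',y)=Q(z,u,0)\,Q(\phi_{\bar u}(z),v,\phi_{u'}(y))\,Q(0,u',y),\label{coc}\\
Q(z,v,y)Q(z',v,y')-Q(z,v,y')Q(z',v,y)=(-1)^k(z-z')(y-y').\label{det}
\end{gather}
Fix words $v_0,\dots,v_k$ of size at least $L$, and put $z_i=\phi_{\bar v_{i-1}}(0)$, $y_i=\phi_{v_i}(0)$. Changing the words $u_i$ one at a time in \eqref{coc}, we find
\begin{equation}\label{add}
\log Q(z,v_0u_1v_1\cdots u_kv_k,y)=\text{const}+\sum_{i=1}^k\log Q(z_i,u_i,y_i)+O(kb^{-L}),
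\end{equation}
where the constant does not depend on the $u_i$.

We identify $(x,r,z)\in\mathbb R\times(\mathbb R\setminus\{0\})\times[0,1]$ with the map $g(y)=x+ry/(1+zy)$. Then
\begin{equation}\label{ren}
g\phi_v=\big(g(\phi_v(0)),\ \pm r\,Q(z,v,0)^{-2},\ \phi_{\bar v}(z)\big).
\end{equation}
Words of size $O(N)$ have $O(N)$ letters, and cylinders with the same number of letters have disjoint interiors. So, for $L=O(N)$,
\begin{equation}\label{cyl}
\text{an interval of length $b^{-L}$ meets at most $b^{o(N)}$ cylinders of size $L+o(N)$.}
\end{equation}

\subsection{Entropy and slices}
Our random variables depend on a parameter $N$ running through a sequence that tends to infinity. Limits are taken along a non-principal ultrafilter on this sequence. As the ultrafilter is arbitrary, the resulting upper bounds hold in the ordinary sense.

We write $H(\cX)$ for the limit of $N^{-1}$ times the Shannon entropy of $\cX$ in base $b$. Conditional entropy and mutual information $I$ are normalised in the same way. All discrete variables below take $b^{O(N)}$ values, so events of probability $o(1)$ do not affect $H$. We say that $\cX$ \emph{determines} $\cX'$ if $H(\cX'|\cX)=0$, and write $\cX\sim\cX'$ if each determines the other. For a real or vector variable $X$,
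\[
X^d:=\lfloor b^{dN}X\rfloor
\]
denotes $X$ \emph{at depth $d$}. Throughout Sections 2--4, $\theta\in(0,1]$ is fixed and $h=\sigma+\theta-1$.

A \emph{slice} consists, for each $N$, of a map $g=(x,r,z)$ with $|r|=b^{o(N)}$ and a nonempty set $\Omega$ of words such that:
\begin{itemize}
\item uniformly in $w\in\Omega$, we have $\|w\|=N+o(N)$, the letters of $w$ are at most $b^{o(N)}$, and $g\phi_w(0)$ is within $b^{-N+o(N)}$ of $C+\mathbb Z$;
\item for each $d>0$, the words of $\Omega$ have in total at most $b^{\theta dN+o(N)}$ distinct subwords of size at most $dN$.
\end{itemize}

Choose $w\in\Omega$ uniformly. For a time $t\in[0,1]$, let $w_t$ be the longest prefix of $w$ of size at most $tN$, so that $\|w_t\|=tN+o(N)$. Define $W[t,t']$ by $w_{t'}=w_tW[t,t']$, and put $y_t:=\phi_{w'}(0)$, where $w=w_tw'$. Let
\[
g_t=(x_t,r_t,z_t)
\]
be the map $b^{\lfloor tN\rfloor}g\phi_{w_t}$, translated by an integer so that $x_t\in[0,1)$. Then $|r_t|=b^{o(N)}$. Let $U_t$ be the fractional part of $g_t(y_t)$, which is also that of $b^{\lfloor tN\rfloor}g\phi_w(0)$. It is within $b^{-(1-t)N+o(N)}$ of $C+\mathbb Z$. Finally, put
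\[
S_t:=(x_t,r_t,z_t),\qquad R_t:=(r_t,z_t),\qquad \Pi[t,t']:=\big(W[t,t'],U_t^{t'-t}\big).
\]

Let $t'=t+m\le1$, $W=W[t,t']$ and $\Pi=\Pi[t,t']$. The definitions, \eqref{ren} and \eqref{cyl} give the following facts, which we use freely.
\begin{enumerate}
\item[(F1)] $W\sim y_t^m\sim z_{t'}^m$, $H(W)\le\theta m$ and $H(U_t^m)\le\sigma m$. Also $(\Pi[t,t'],\Pi[t',t''])\sim\Pi[t,t'']$.
\item[(F2)] $(z_t^d,W)\sim z_{t'}^{d+m}$. Given this variable, $r_t^d\sim r_{t'}^d$.
\item[(F3)] $(S_t^m,W)\sim(R_t^m,\Pi)$. If $d\ge m$, then $x_t^d\sim x_{t'}^{d-m}$ given $(R_t^d,\Pi)$.
\end{enumerate}

Call a variable \emph{basic} if it is equivalent to a finite tuple of variables $W[t,t']$, $\Pi[t,t']$, $z_t^d$, $R_t^d$, $S_t^d$. By (F1)--(F3), moving the parameters by $\eps$ changes such a tuple by conditional entropy $O(\eps)$ in both directions. In particular, its entropy is Lipschitz in the parameters.

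\begin{lemma}\label{equi}
After replacing $\Omega$ by a subset of relative size $b^{-o(N)}$, every basic variable $\cX$ satisfies $-N^{-1}\log_b\mathbb P(\cX=\cX(w))\to H(\cX)$ in probability.
\end{lemma}

\begin{proof}
Enumerate the tuples with rational parameters, and regard them as partitions of $\Omega$. Classify words by the cardinalities, up to a factor $2$, of their cells in the first $\lfloor\log N\rfloor$ partitions. There are $b^{o(N)}$ classes; keep the largest one, $\Omega'$. In any of these partitions, the cells which retain less than a proportion $b^{-\eps N}$ of their elements contain at most $b^{-\eps N}\#\Omega=o(\#\Omega')$ words of $\Omega'$. This proves the claim for rational parameters. It extends to all basic variables, because the normalised information functions of $\cX$ and $\cX'$ differ in $L^1$ by at most $H(\cX|\cX')+H(\cX'|\cX)+o(1)$.
\end{proof}

We always make this replacement. It has the following consequence.
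\begin{enumerate}
\item[(F4)] Suppose that $\cX$ and $(\cX,X^d)$ are basic and $H(X^d|\cX)>0$. Then two copies of $X$, conditionally independent given $\cX$, are at distance at least $b^{-dN}$ with probability tending to one.
\end{enumerate}

\section{Proof of the first statement of Theorem \ref{A}}

\subsection{Distribution of continuants}
Write $e(x)=e^{2\pi ix}$. We use the following consequence of Bourgain's sum-product theorem \cite{Bo}.

\begin{lemma}[{\cite[Proposition 3.2]{BD}}]\label{bourgain}
For each $\omega_0>0$ there are $k\in\mathbb N$ and $\eps_0>0$ with the following property. Let $|\eta|\ge1$, and let $\mu_1,\dots,\mu_k$ be measures of mass at most one on $[1,2]$ such that $(\mu_i\times\mu_i)\{|x-x'|\le\rho\}\le\rho^{\omega_0}$ for $|\eta|^{-1}\le\rho\le|\eta|^{-\eps_0}$. Then
\[
\Big|\int e(\eta x_1\cdots x_k)\,d\mu_1\cdots d\mu_k\Big|\ll_{\omega_0}|\eta|^{-\eps_0}.
\]
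\end{lemma}

\begin{lemma}\label{cont}
For each $\omega\in(0,1]$ there is an integer $M_0$, and for each integer $M>M_0$ an integer $k_1$, with the following property. Let $\delta\to0$, and let each of $\cA_1,\dots,\cA_{k_1}$ be a set of at least $\delta^{-\omega}$ words $u$ with $q(u)^{-2}=\delta^{1+o(1)}$. Let $v$ be the concatenation of independent uniform elements of these sets. Then for small $\delta$, all $z,y\in[0,1]$ and all $\lambda\in\mathbb R$,
\[
\mathbb P\big(|\log Q(z,v,y)-\lambda|\le\delta^M\big)\le\delta^{M-M_0}.
\]
\end{lemma}

\begin{proof}
Call the independent factors \emph{pieces}. By \eqref{cyl}, if $u$ consists of at least $l$ pieces and $\mathcal I$ is an interval of length $O(\delta^l)$, then
\begin{equation}\label{fro}
\mathbb P(\phi_u(y)\in\mathcal I)+\mathbb P(\phi_{\bar u}(z)\in\mathcal I)\le\delta^{\omega l-o(1)}.
\end{equation}
Take $k,\eps_0$ from Lemma \ref{bourgain} with $\omega_0=\omega/4$. Fix an integer $j_1\ge3+6/\eps_0$, and put $M_0=(2k+1)(j_1+4)+j_1+1$. We first show that a word $v$ of $M$ pieces satisfies
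\begin{equation}\label{decay}
|\mathbb E\,e(\xi\log Q(z,v,y))|\le\delta^{\omega/5}\qquad\text{for }\delta^{1-M_0}\le|\xi|\le\delta^{-M}.
\end{equation}

Choose the integer $j$ with $\delta^{-j_1}\le|\xi|\delta^j<\delta^{-j_1-1}$. Write $v=uv'u'$, where $v'$ has $j$ pieces and $u,u'$ have at least one each. Use \eqref{coc}, apply the Cauchy--Schwarz inequality in $u$ and in $u'$, and expand the resulting logarithm by \eqref{det}. The fourth power of the left side of \eqref{decay} is then at most
\begin{equation}\label{box}
\Big|\mathbb E\,e\Big(\pm\xi\frac{(z'-z'')(y'-y'')}{Q(z',v',y'')Q(z'',v',y')}\Big)\Big|+O(\delta).
\end{equation}
Here $z',z''$ are independent copies of $\phi_{\bar u}(z)$, and $y',y''$ of $\phi_{u'}(y)$. The sign is given by the parity of the number of letters of $v'$. By \eqref{fro}, at a cost $\delta^{\omega-o(1)}$ we may fix these four points with both differences at least $\delta$ in modulus.

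Split $v'=v_0u_1v_1\cdots u_kv_k$ into words of at least $j_1+4$ pieces each, and define $z_i,y_i$ as in \eqref{add}. For an independent copy $u_i'$ of $u_i$, the function
\[
y\mapsto\log Q(z_i,u_i,y)-\log Q(z_i,u_i',y)
\]
is monotone, with derivative of modulus at least $|\phi_{\bar u_i}(z_i)-\phi_{\bar u_i'}(z_i)|/4$. Let $3\le l\le j_1$. Applying \eqref{fro} to $u_i'$ and then to $v_i$, we see that its value at $y_i$ has modulus at most $\delta^{2l}$ with probability at most $\delta^{\omega l-o(1)}$. By Markov's inequality, at a further cost $\delta^{\omega-o(1)}$ we may fix the $v_i$ so that all these probabilities, now conditional on the $v_i$, are at most $\delta^{\omega(l-1)}$.

Divide the values of each $u_i$ into $\delta^{-o(1)}$ classes, according to parity and to the dyadic range of $Q(z_i,u_i,y_i)^{-2}$. On a product of classes, \eqref{add} shows that the phase in \eqref{box} is $\eta\zeta_1\cdots\zeta_k+O(\delta)$. Here $\zeta_i\in[1,2]$ is a constant multiple of $Q(z_i,u_i,y_i)^{-2}$, and $\delta^{3-j_1}\le|\eta|\le\delta^{-j_1-2}$. For $\delta^{2l+2}\le\rho\le\delta^{2l}$ and $l\ge3$ we have $\delta^{\omega(l-1)}\le\rho^{\omega/4}$. Since $|\eta|^{-\eps_0}\le\delta^6$, Lemma \ref{bourgain} applies, and each product of classes contributes $O(\delta)$. This proves \eqref{decay}.

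Now take $\lceil5M/\omega\rceil$ words of $M$ pieces, separated and surrounded by words of $3M$ pieces. This defines $k_1$. Conditioning on the separating words and using \eqref{add} and \eqref{decay}, we bound the characteristic function of $\log Q$ by $O(\delta^M)$ on the same range of $\xi$. The probability in the lemma is at most a constant times
\[
\delta^M\int_{|\xi|\le\delta^{-M}}|\mathbb E\,e(\xi\log Q)|\,d\xi\ll\delta^{M-M_0+1}.\qedhere
\]
\end{proof}

\subsection{Entropy at most scales}
Consider a slice and a time $t_0$. Write $H_*$ and $I_*$ for entropy and information conditioned on $w_{t_0}$.

\begin{lemma}\label{slope}
Let $\omega\in(0,1]$, take $M_0,M,k_1$ from Lemma \ref{cont} for $\omega/2$, and put $k_2=k_1+M$. Let $\ell=ML$ and $t_0\le t<t'=t+k_2L\le1$. Divide $[t,t']$ into $k_2$ intervals of length $L$, with associated variables $W_i$ and $\Pi_i$. If $H_*(W_i)\ge\omega L$ for all $i$, then
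\[
H_*(R_{t'}^\ell|z_{t'}^\ell)\ge\ell-M_0L-\Big(\sum_iH_*(\Pi_i)-H_*(\Pi[t,t']\,|R_t^\ell)\Big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{equi}, outside an event of probability $o(1)$, each $W_i$ lies in a set $\cA_i$ which depends only on $w_{t_0}$ and has $b^{H_*(W_i)N+o(N)}$ elements. The variable $z_{t'}^\ell$ is equivalent to the last $M$ of the $W_i$. By \eqref{coc} and \eqref{ren}, the pair $(R_t^\ell,R_{t'}^\ell)$ therefore determines points $z,y$ and the number $\log Q(z,W_1\cdots W_{k_1},y)$ at depth $\ell$. Lemma \ref{cont} with $\delta=b^{-LN}$ gives
\[
H_*(W[t,t']\,|R_t^\ell,R_{t'}^\ell)\le\sum_{i\le k_1}H_*(W_i)-(M-M_0)L .
\]
Adding $H_*(R_{t'}^\ell)\le H_*(R_{t'}^\ell|z_{t'}^\ell)+\sum_{i>k_1}H_*(W_i)$ proves the claim with $W$ in place of $\Pi$. The bracket is the relative entropy of a joint law with respect to the product of its marginals, so it can only increase when each $W_i$ is refined to $\Pi_i$.
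\end{proof}

\begin{proposition}\label{most}
For all $\omega,\eps\in(0,1]$ there is $c>0$ with the following property. Suppose a slice satisfies $H(w_{t'})-H(w_t)\ge\omega(t'-t)$ whenever $[t,t']\subset[t_0,t_0+m]$ and $t'-t\ge cm$. Then for some $\ell\in[cm,\eps m]$,
\[
\int_{t_0}^{t_0+m-\ell}\big(2\ell-H_*(S_t^\ell|z_t^\ell)\big)\,dt\le\eps\ell m .
\]
\end{proposition}

\begin{proof}
It suffices to obtain $O(\eps\ell m)$ with an absolute constant. Put
\[
\Phi(L):=\frac1{mL}\int_{t_0}^{t_0+m-L}H_*(\Pi[t,t+L])\,dt ,
\]
and define $\Phi^*(L)$ likewise with $H_*(\Pi[t,t+L]\,|R_t^L)$. Then $0\le\Phi^*\le\Phi\le2$. By (F2), $R_t^{L'}$ and $\Pi[t,t']$ determine $R_{t'}^{L'}$. So the chain rule, along intervals of length $L'\le L$, gives
\[
\Phi(L)\le\Phi^*(L')+4L'/L .
\]

Choose $M>M_0/\eps$ in Lemma \ref{slope}, and put $\delta=\eps/k_2$. Let $L_1=\eps m/k_2$ and $L_{i+1}=\delta L_i/(8k_2)$. If $\sup\Phi>\inf\Phi^*+\delta$ on $[L_i,k_2L_i]$, then $\inf\Phi^*$ is larger by $\delta/2$ on the next such range. Hence for some $L=L_i$ with $i\le5/\delta$,
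\begin{equation}\label{stab}
\sup\Phi\le\inf\Phi^*+\delta\quad\text{on }[L,k_2L].
\end{equation}
This fixes $c$. Put $\ell=ML$, and abbreviate $S_t^\ell,R_t^\ell,z_t^\ell,\Pi[t,t+\ell]$ to $S,R,z,\Pi$. Integrating Lemma \ref{slope} and using \eqref{stab}, we get
\begin{equation}\label{av}
\int\big(\ell-H_*(R|z)\big)\,dt=O(\eps\ell m),\qquad \int I_*(\Pi;R)\,dt\le\eps\ell m .
\end{equation}

Let $\Pi'$ be a copy of $\Pi$, conditionally independent given $(w_{t_0},S)$. By (F4), the two values of $y_t$ are $b^{-LN}$ apart with probability tending to one. Subtracting the two relations
\begin{equation}\label{line}
U_t\equiv x_t+r_ty_t/(1+z_ty_t)\pmod 1
\end{equation}
shows that $(\Pi,\Pi',z)$ determines $r_t^{\ell-L}$. Thus $H_*(S|\Pi,\Pi',z)\le L$, and
\[
H_*(R|z)+H_*(S|R)+2H_*(\Pi|S)=H_*(S,\Pi,\Pi'|z)\le2H_*(\Pi)+L .
\]
By (F3), $H_*(\Pi)=I_*(\Pi;R)+H_*(S|R)+H_*(\Pi|S)$. Therefore
\[
H_*(S|R)\ge H_*(R|z)-2I_*(\Pi;R)-L .
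\]
Since $H_*(S|z)=H_*(R|z)+H_*(S|R)$, the result follows from \eqref{av}.
\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{upper}
Every slice satisfies $\#\Omega\le b^{\max\{h,0\}N+o(N)}$.
\end{proposition}

\begin{proof}
Otherwise $H(w_1)>\omega>\max\{h,0\}$ for some $\omega$. The Lipschitz function $H(w_t)$ then has derivative greater than $\omega$ at some $t_0\in(0,1)$. For any $\eps$, Proposition \ref{most} applies on a sufficiently short interval $[t_0,t_0+m]$. In the notation of its proof, some $t$ has $H_*(S|R)\ge(1-\eps)\ell$. Hence
\[
(\sigma+\theta)\ell\ge H_*(\Pi|R)=H_*(S|R)+H_*(\Pi|S)\ge(1-\eps+\omega)\ell ,
\]
which is false for small $\eps$.
\end{proof}

Now let $F$ be $\theta$-thin with $C\cap F\ne\emptyset$. For each $x\in C\cap F$, take the shortest prefix of its expansion of size greater than $N$. These words form a slice with $g(y)=y$, and their cylinders cover $C\cap F$ by intervals of length at most $b^{-N}$. Proposition \ref{upper} proves Theorem \ref{A}(i). \qed

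\section{Proof of the second statement of Theorem \ref{A}}

Assume $h>0$. In any slice, the values of $W[t,t+m]$ compatible with a given value of $S_t^m$ form a slice at scale $mN$. Applying Proposition \ref{upper} to the worst value, we find that
\begin{equation}\label{branch}
\text{given $S_t^m$, the word $W[t,t+m]$ takes at most $b^{hmN+o(N)}$ values.}
\end{equation}
Call a slice \emph{maximal} if $\#\Omega=b^{hN+o(N)}$. In a maximal slice, \eqref{branch} forces $H(w_t)=ht$ for all $t$. Consequently
\begin{equation}\label{markov}
H(W[t,t+m]\,|\cX)=hm\quad\text{if $w_t$ determines $\cX$ and $\cX$ determines $S_t^m$.}
\end{equation}
In other words, $I(W[t,t+m];w_t|S_t^m)=0$.

\subsection{Two entropy inequalities}
The first inequality is an entropy form of the fact that convolution with a Cantor measure improves $L^p$ spaces \cite{Ob}. Its proof is the standard one for hypercontractivity \cite{AG}.

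\begin{lemma}\label{hyper}
There is $\kappa>1/2$, depending only on $C$, with the following property. If $|A|\le b^{\eta N}$ and $U\in[0,1)$ is within $b^{-\ell N+o(N)}$ of $C+\mathbb Z$, then
\[
\kappa\big(2\ell-H(A^\ell)-H((A+U)^\ell)\big)\le(1+\sigma)\ell-H(A^\ell,U^\ell)+O(\eta).
\]
The same holds with all entropies conditioned on any further variable.
\end{lemma}

\begin{proof}
After an affine change of variables we may assume that $0\in\cD$ and $\gcd\cD=1$. Write $\mathrm{KL}$ for relative entropy with respect to the uniform law. We claim that, for some $\kappa>1/2$, every random pair $(a,u)\in\mathbb Z/b\times\cD$ satisfies
\begin{equation}\label{one}
\kappa\big(\mathrm{KL}(a)+\mathrm{KL}(a+u)\big)\le\mathrm{KL}(a,u).
\end{equation}
Each term in the bracket is at most $\mathrm{KL}(a,u)$. Equality for both means that the joint density is a function of $a$ and also a function of $a+u$. Since $\cD-\cD$ generates $\mathbb Z/b$, the density is then constant. Near the uniform law, with density $1+f$, the ratio of the bracket to $\mathrm{KL}(a,u)$ is asymptotic to
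\[
\big(\|\mathbb E(f|a)\|_2^2+\|\mathbb E(f|a+u)\|_2^2\big)/\|f\|_2^2 .
\]
Its maximum over $f$ of mean zero is less than $2$ for the same reason. Compactness gives \eqref{one}.

Next let $a\in\mathbb Z/b^k$, and let $u$ have $k$ digits in $\cD$. Reveal their digits starting from the least significant. The earlier digits determine the carry, so \eqref{one} applies at each step. The chain rule and the convexity of $\mathrm{KL}$ give \eqref{one} for $k$ digits with the same $\kappa$. Finally, reduce $A$ and $U$ modulo one and round them to $k=\lfloor\ell N\rfloor$ digits, those of $U$ in $\cD$. This changes the normalised entropies by $O(\eta)$. The conditional version follows by averaging.
\end{proof}

The next lemma is the main tool. It says that if the value of a random polynomial reveals nothing about its non-constant part, then its constant term has almost full entropy. Conditionally independent copies are used as in entropy sumset theory \cite{Ta}.

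\begin{lemma}\label{core}
For each $\eps>0$ there is $\delta\in(0,\eps)$ with the following property. Consider a maximal slice and $[t,t+m]\subset[0,1]$. Let $\cG$, $X$ and $Z=(Z_1,Z_2)$ be functions of $w_t$, where $\cG$ determines $R_t^m$ and $X,Z_1,Z_2$ are real of modulus at most $b^{o(N)}$. Put
\begin{gather*}
\cY=(S_t^m,W[t,t+m]),\qquad Y=y_t/(1+z_ty_t),\\
V=X+(Z_1+Z_2Y)Y,\qquad \dot V=Z_1+2Z_2Y .
\end{gather*}
Suppose that
\begin{enumerate}
\item[(a)] $I(X^m,Z^m;\cY\,|\cG)\le\delta m$;
\item[(b)] $I(Z^m;\cY,V^m|\cG)\le\delta m$;
\item[(c)] two copies of $\dot V$, conditionally independent given $(\cG,\cY,V^m)$, are at distance at least $b^{-\delta mN}$ with probability tending to one.
\end{enumerate}
Then $H(X^m|\cG,Z^m)\ge(1-\eps)m$.
\end{lemma}

\begin{proof}
It suffices to reach $(1-O(\eps))m$ for small $\eps$. Implied constants depend only on $C$ and $\theta$. By Proposition \ref{most} on $[t+\eps m,t+m]$, there is $\ell\in[cm,\eps m]$, with $c=c(\eps,h)>0$, such that
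\begin{equation}\label{tau}
\int_{\eps m}^{m-\ell}\tau(d)\,\mathrm dd\le\eps\ell m,\qquad \tau(d):=2\ell-H(S_{t+d}^\ell|z_{t+d}^\ell,w_{t+\eps m}).
\end{equation}

\emph{The first copy.} Let $(X',Z')$ be a copy of $(X,Z)$, conditionally independent given $(\cG,\cY,V^m)$. Up to an error $b^{-mN+o(N)}$,
\[
X'=X+p(Y),\qquad p(Y):=\big(Z_1-Z_1'+(Z_2-Z_2')Y\big)Y .
\]
By conditional independence, $I(Z'^m;X^m,Z^m,\cY|\cG)$ is at most the quantity in (b). Hence
\begin{equation}\label{indep}
I(X^m,Z^m,Z'^m;\cY\,|\cG)\le2\delta m .
\end{equation}
Put $\cK=(\cG,Z^m,Z'^m,S_t^m,W[t,t+\eps m])$. Exchanging the two copies shows that
\begin{equation}\label{sym}
H(X'^d|\cK)=H(X^d|\cK)\qquad(0\le d\le m).
\end{equation}
Let $\lambda$ be a function of $\cK$ which approximates $p'(Y)/r_t$ within $b^{-\eps mN+o(N)}$, where $p'$ is the derivative of $p$. By (c), we may assume $b^{-2\delta mN}\le|\lambda|\le b^{o(N)}$.

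Fix $d\in[\eps m,m-\ell]$, and write
\begin{gather*}
\cO=(\cK,X^d),\qquad \cW=W[t,t+d],\qquad S=S_{t+d}^\ell,\qquad z=z_{t+d}^\ell,\\
\Pi=\Pi[t+d,t+d+\ell],\qquad U=U_{t+d}.
\end{gather*}
Let $A$ be the fractional part of $b^{dN}X$, and let $B=A+\lambda U$. The pair $(\cO,\cW)$ determines $S$ and $X'^d$, and confines $Y$ to an interval of length $b^{-dN+o(N)}$. Linearise $p$ on this interval and use \eqref{line}. As $\ell\le\eps m\le d$, we get $X'^{d+\ell}\sim B^\ell$ given $(\cO,\cW)$. By \eqref{sym},
\[
H(B^\ell|\cO,\cW)\le H(X'^{d+\ell}|\cK,X'^d)=H(A^\ell|\cO).
\]
On the other hand, \eqref{indep} gives
\[
H(B^\ell|\cO,\cW,\Pi)=H(A^\ell|\cO,\cW,\Pi)\ge H(A^\ell|\cO)-2\delta m .
\]
Hence $I(B^\ell;\Pi|\cO,\cW)\le2\delta m$.

\emph{The second copy.} Let $(\tilde A,\tilde\Pi)$ be a copy of $(A,\Pi)$, conditionally independent given $(\cO,\cW,B^\ell)$. A tilde marks the other variables of this copy as well. From \eqref{indep}, \eqref{markov} and the last bound,
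\begin{align*}
H(S|\cO,A^\ell,z)&\ge2\ell-\tau(d)-2\delta m,\\
H(\Pi|\cO,\cW,A^\ell)&\ge h\ell-2\delta m,\\
H(\tilde\Pi|\cO,\cW,A^\ell,\Pi)=H(\Pi|\cO,\cW,B^\ell)&\ge h\ell-4\delta m .
\end{align*}
Let $\rho$ be the limit of the expectation of $\min\{\ell,-N^{-1}\log_b|y_{t+d}-\tilde y_{t+d}|\}$. Condition on this minimum, rounded to an arbitrarily fine fixed grid. Then \eqref{branch} gives $H(\tilde\Pi|S,\Pi)\le h(\ell-\rho)$, so $\rho\le4\delta m/h$. As in the proof of Proposition \ref{most}, \eqref{line} gives $H(S|\Pi,\tilde\Pi,z)\le\rho$. Adding the three displayed bounds, we obtain
\[
H(\Pi,\tilde\Pi|\cO,A^\ell)\ge2(\sigma+\theta)\ell-\tau(d)-O(\delta m).
\]
The two words in $(\Pi,\tilde\Pi)$ account for at most $2\theta\ell$. Therefore
\begin{equation}\label{pair}
H(U^\ell,\tilde U^\ell|\cO,A^\ell)\ge2\sigma\ell-\tau(d)-O(\delta m).
\end{equation}

\emph{Conclusion.} Put $\Gamma(d)=\ell-H(A^\ell|\cO)$. Apply Lemma \ref{hyper} to $A/\lambda$ and $U$, conditionally on $(\cO,\tilde U^\ell)$. At depth $\ell-O(\delta m)$ we have $A/\lambda+U=\tilde A/\lambda+\tilde U$, and $\tilde A$ has the same law as $A$ given $\cO$. So both entropies on the left of that lemma are at most $\ell-\Gamma(d)+O(\delta m)$. By \eqref{pair}, the joint entropy on the right is at least $(1+\sigma)\ell-\Gamma(d)-\tau(d)-O(\delta m)$. Thus
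\[
(2\kappa-1)\Gamma(d)\le\tau(d)+O(\delta m).
\]
Now $H(A^\ell|\cO)=H(X^{d+\ell}|\cK)-H(X^d|\cK)$. Integrating in $d$ and using \eqref{tau} yields
\[
H(X^m|\cK)\ge\big(1-O(\eps)-O(\delta/c)\big)m .
\]
Take $\delta=c\eps$.
\end{proof}

\subsection{Lower bound}
The proof has four steps. In the first two we work in a maximal slice. For a given depth $d$, we let $\hat g=(\hat x,\hat r,\hat z)$ denote $g_t$ with its parameters rounded down to multiples of $b^{-dN}$.

\subsubsection{Step I: Entropy of the slope and the curvature}

\begin{lemma}\label{stepone}
If $0<j\le ht_1$ and $t_1\le1$, then $H(R_{t_1}^j)\ge j$.
\end{lemma}

\begin{proof}
The function $\Theta(a):=H(W[a,t_1],R_{t_1}^j)$ is Lipschitz and non-increasing on $[0,t_1-j]$. We have $\Theta(0)\ge ht_1\ge j$ and $\Theta(t_1-j)=H(R_{t_1}^j)$. If the lemma fails, then
\[
\cA:=\{a>0:\Theta(a)<j,\ \Theta'(a)<0\}
\]
has positive measure $|\cA|$. By (F2), $R_{a+d'}^{d'}$ determines $R_{a+d}^d$ for $d\le d'\le j$, and all these variables are determined by $(W[a,t_1],R_{t_1}^j)$.

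Fix $\eps$, take $\delta$ from Lemma \ref{core}, and let $m$ be small. For $a\in\cA$ with $a\ge m$, and $m\le d\le j-m$, put $t=a+d$ and
\[
\cG=R_t^d,\qquad X=b^{dN}\log(r_t/\hat r),\qquad Z_1=-2b^{dN}(z_t-\hat z),\qquad Z_2=0 .
\]
Then $V=b^{dN}\log\big(g_t'(y_t)/\hat g'(y_t)\big)+O(b^{-dN})$. So, given $\cG$,
\begin{gather*}
(X^m,Z^m)\sim R_t^{d+m},\qquad (W[t,t+m],V^m)\sim R_{t+m}^{d+m},\\
Z^{m'}\sim W[a-m',a]\quad\text{for }m'\le m .
\end{gather*}
Consider
\[
e_1:=I(R_t^{d+m};\cY\,|R_t^d),\qquad e_2:=I(W[a-m,a];R_{t+m}^{d+m}|R_t^d).
\]
For fixed $t$, the quantity $e_1$ is an increment of the monotone function $d\mapsto H(\cY|R_t^d)$, which is at most $2m$. For fixed $a$, the quantity $e_2$ is an increment of the monotone function $d\mapsto H(W[a-m,a]\,|R_{a+d}^d)$, which is at most $m$. Hence the integral of $e_1+e_2$ over $(a,d)$ is $O(m^2)$, and $(e_1+e_2)/m\to0$ in measure as $m\to0$.

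The quantity in (a) is $e_1$, and that in (b) is at most $e_1+e_2$. Moreover $\dot V=Z_1$, and
\[
H(Z^{\delta m}|\cG,\cY,V^m)\ge\Theta(a-\delta m)-\Theta(a)-e_1 .
\]
Since $\Theta'(a)<0$, it follows from (F4) that (a), (b) and (c) all hold outside a set of $(a,d)$ whose measure tends to zero with $m$. Where they hold, Lemma \ref{core} gives
\[
H(R_{t+m}^{d+m})-H(R_t^d)\ge H(V^m|\cG,\cY,Z^m)\ge H(X^m|\cG,Z^m)-e_1\ge(1-2\eps)m .
\]
For fixed $a$, the left side is non-negative and its integral in $d$ is at most $m\Theta(a)$. Letting $m\to0$ and then $\eps\to0$, we get $\int_\cA\Theta\ge j|\cA|$. This contradicts the definition of $\cA$.
\end{proof}

\subsubsection{Step II: Entropy at the last scale}

\begin{proposition}\label{last}
There is $\eta\in(0,1)$, depending only on $C$ and $\theta$, such that every maximal slice satisfies
\[
H(S_{1-\eta}^\eta|z_{1-\eta}^\eta)\ge(2-h/2)\eta .
\]
\end{proposition}

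\begin{proof}
Put $j=h/4$, $j_0=\theta j/12$ and $t_*=1-j_0$. We first prove that
\begin{equation}\label{flat}
H(x_{t_*}^{j_0}|R_{t_*}^{j_0})=j_0 .
\end{equation}
Fix $\eps$, take $\delta$ from Lemma \ref{core}, let $m$ be small, and let $D\in[t_*,1]$. For $t\in[D-j,1-2j_0]$ put $d=D-t$, so that $d\ge j_0$. Take $\cG=S_t^d$ and
\[
X=b^{dN}(x_t-\hat x),\qquad Z_1=b^{dN}(r_t-\hat r),\qquad Z_2=-b^{dN}\hat r(z_t-\hat z).
\]
Then $V=b^{dN}(g_t(y_t)-\hat g(y_t))+O(b^{-dN+o(N)})$. By \eqref{markov}, the quantity in (a) vanishes. Define
\begin{align*}
f(t)&:=H(X^m|\cG,Z^m)=H(x_t^{d+m}|S_t^d,R_t^{d+m}),\\
\zeta(t)&:=H(Z^{\delta m}|\cG)=H(R_t^{d+\delta m}|S_t^d).
\end{align*}
The pair $(\cG,\cY)$ determines $S_{t+m}^{d-m}$ and $R_{t+m}^d$. Given this pair, $V^m\sim x_{t+m}^d$ and $\dot V^{\delta m}\sim R_{t+m}^{d+\delta m}$. So the quantity in (b) is
\[
H(V^m|\cG,\cY)-f(t)\le f(t+m)-f(t)=:e_3(t).
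\]
Since $0\le f\le m$, we have $\int e_3\,dt\le m^2$.

Take two continuations of $w_t$, conditionally independent given $w_t$. By \eqref{markov}, their words $W[t,t+m]$ together carry no information about $w_t$ given $\cG$. By (F4), their values of $Y$ are $b^{-o(N)}$ apart. So these words and the two values of $\dot V^{\delta m}$ determine $Z^{\delta m}$ given $\cG$. Hence $H(\dot V^{\delta m}|\cG,\cY)\ge\zeta(t)/2$, and
\[
H(\dot V^{\delta m}|\cG,\cY,V^m)\ge\zeta(t)/2-e_3(t).
\]
As $\zeta\le2\delta m$, both (b) and (c) hold at any time $t$ with $\zeta(t)>2e_3(t)$.

To find such a time, put $\tau=\delta m/2$ and $\Psi(t)=H(S_t^{D-t+2\tau})$. By (F2) and (F3), the pair $(S_{t+\tau}^{d+\tau},U_t^\tau)$ determines $W[t,t+\tau]$ and $S_t^d$. Together with $R_t^{d+2\tau}$ it determines $S_t^{d+2\tau}$. Using \eqref{markov}, we get
\[
\Psi(t)+h\tau=H(S_t^{d+2\tau},W[t,t+\tau])\le\Psi(t+\tau)+\sigma\tau+\zeta(t).
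\]
Lemma \ref{stepone} gives $\Psi(D-j)\ge j$, and trivially $\Psi(1-2j_0)\le6j_0+O(\tau)$. Since $\sigma-h=1-\theta$, integration gives
\[
\int\zeta\,dt\ge\tau\big(j-6j_0-(1-\theta)j-O(\tau)\big)=\tau\big(\theta j/2-O(\tau)\big).
\]
For small $m$ this exceeds $2m^2$, uniformly in $D$. So Lemma \ref{core} applies at some $t$, and $f(t)\ge(1-\eps)m$ there.

The pair $(S_t^d,W[t,t_*])$ determines $x_{t_*}^{D-t_*}$ and $R_{t_*}^{j_0}$. By (F3) and \eqref{markov},
\[
H(x_{t_*}^{D-t_*+m}|x_{t_*}^{D-t_*},R_{t_*}^{j_0})\ge H(x_t^{d+m}|S_t^d,R_t^{d+m},W[t,t_*])=f(t).
\]
Take $j_0/m$ to be an integer, sum over $D=t_*,t_*+m,\dots,1-m$, and let $\eps\to0$. This proves \eqref{flat}.

By \eqref{flat}, (F3) and \eqref{markov}, $H(\Pi[t_*,1]\,|R_{t_*}^{j_0})=(\sigma+\theta)j_0$, which is the largest possible value. The chain rule and (F2) then give
\begin{equation}\label{full}
H(\Pi[t,t']\,|R_t^\ell)=(\sigma+\theta)(t'-t)\qquad(t_*\le t<t'\le1,\ \ell\le j_0).
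\end{equation}
Apply Lemma \ref{slope} with $t_0=0$, $t=t_*$, $\omega=h$, $M>2M_0/h$ and $L=j_0/(k_2+M)$. Put $\eta=ML$, so that $t'=1-\eta$. The bracket in that lemma vanishes by \eqref{full}, so $H(R_{1-\eta}^\eta|z_{1-\eta}^\eta)\ge(1-h/2)\eta$. Finally, \eqref{full} on $[1-\eta,1]$, with (F3) and \eqref{markov}, gives $H(S_{1-\eta}^\eta|R_{1-\eta}^\eta)=\eta$.
\end{proof}

\subsubsection{Step III: Convergence of the intersection densities}
Let $\mu$ be the natural measure on $C$. Given a block system, let $\nu_k$ be the law of the number with expansion $v_{k+1}v_{k+2}\cdots$, where the $v_l\in\cB_l$ are independent and uniform. Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with integral one, and put $\chi_N(u)=b^N\chi(b^Nu)$. Define
\[
J_N^k(g):=\iint\chi_N(u-g(y))\,d\mu(u)\,d\nu_k(y),\qquad \Delta_N^k:=J_{N+1}^k-J_N^k .
\]
For $n\le N$ and $l\ge k$, self-similarity gives
\begin{equation}\label{split}
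J_N^k(g)=\frac{b^{(1-\sigma)n}}{\#(\cB_{k+1}\cdots\cB_l)}\sum_{p,v}J_{N-n}^l(b^ng\phi_v-p),
\end{equation}
where $v\in\cB_{k+1}\cdots\cB_l$ and $p$ runs over the integers with $n$ digits in $\cD$. The same identity holds for $\Delta$.

\begin{proposition}\label{conv}
For each $\eps>0$ there is $c\in(0,\eps)$ such that every $(\theta,c)$-regular system satisfies, for all large $N$,
\[
J_N^k(g)\le b^{\eps N},\qquad |\Delta_N^k(g)|\le b^{-cN},
\]
whenever $T_k\le N$ and $g=(x,r,z)$ has $|\log_b|r||\le3cN$.
\end{proposition}

\begin{proof}
Suppose not. Then there are counterexamples with $c\to0$, in which $N$ may be taken as large as we please. We take it so large that all errors in the definition of regularity are $o(N)$ for $T_l\le4N$. In this range $T_{l+1}-T_l=o(N)$, and $\cB_{l+1}\cdots\cB_{l'}$ consists of $b^{\theta(T_{l'}-T_l)+o(N)}$ words of size $T_{l'}-T_l+o(N)$.

Let $T_l\le2N$, let $g'$ have slope of modulus $b^{o(N)}$, and let $N'=dN+O(1)$ with $d\in(0,1]$ fixed. Choose $l'$ with $T_{l'}-T_l=N'+o(N)$. The words of $\cB_{l+1}\cdots\cB_{l'}$ whose cylinders are mapped by $g'$ to within $b^{-N'}$ of $C$, if there are any, form a slice $\Omega'$ at scale $N'$. Since $\mu$ gives mass $O(\rho^\sigma)$ to intervals of length $\rho$, Proposition \ref{upper} yields
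\begin{equation}\label{count}
J_{N'}^l(g')+|\Delta_{N'}^l(g')|\le b^{-hN'+o(N)}\#\Omega'\le b^{o(N)} .
\end{equation}
In the same way, the derivatives of $\Delta_{N'}^l$ in $(x,r,z)$ are at most $b^{N'+o(N)}$. By \eqref{count}, the first inequality of the proposition holds. So our counterexamples satisfy $|\Delta_N^k(g)|\ge b^{-o(N)}$.

Take $\eta$ from Proposition \ref{last}. Apply \eqref{split} to $\Delta$, with $n=\lfloor(1-\eta)N\rfloor$ and $T_l-T_k=n+o(N)$, and put $N'=N-n$. The factor in front of the sum is $b^{-hn+o(N)}$. By Proposition \ref{upper} there are at most $b^{hn+o(N)}$ nonzero terms, and each is at most $b^{o(N)}$ in modulus. Each $v$ occurs in at most $b^{o(N)}$ of them. Hence $b^{hn-o(N)}$ words $v$ satisfy
\begin{equation}\label{exc}
|\Delta_{N'}^l(b^ng\phi_v-p)|\ge b^{-o(N)}\quad\text{for some }p .
\end{equation}
By \eqref{count}, each such $v$ has $b^{hN'-o(N)}$ continuations in the corresponding set $\Omega'$. The resulting words form a maximal slice with the map $g$.

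We now bound the number of maps satisfying \eqref{exc} by averaging over the slope, as in Kaufman's proof of the projection theorem \cite{Ka}. Fix $z$, and let $\nu$ be the image of $\nu_l$ under $y\mapsto y/(1+zy)$. By \eqref{cyl}, $\nu$ gives mass at most $b^{o(N)}\rho^\theta$ to intervals of length $\rho\ge b^{-N}$. Hence, for $1\le|\xi|\le b^N$ and $T\ge1$,
\[
\int_{|r|\le b^{o(N)}}|\hat\nu(r\xi)|^2dr\le b^{o(N)}|\xi|^{-\theta},\qquad \int_{|\xi|\le T}|\hat\mu(\xi)|^2d\xi\ll T^{1-\sigma}.
\]
The multiplier $\hat\chi_{N'+1}-\hat\chi_{N'}$ is $O(b^{-N'}|\xi|)$, and decays rapidly beyond $|\xi|=b^{N'}$. Plancherel's theorem in $x$ gives
\[
\int_{|r|\le b^{o(N)}}\int_{\mathbb R}|\Delta_{N'}^l(x,r,z)|^2\,dx\,dr\le b^{-hN'+o(N)} .
\]
Combine this with the bound on the derivatives. Above each interval of $z$ of length $b^{-N'}$, the maps satisfying \eqref{exc} meet at most $b^{(2-h)N'+o(N)}$ cubes of side $b^{-N'}$. The prefixes $v$ and $w_{1-\eta}$ differ by a word of size $o(N)$. So our maximal slice has $H(S_{1-\eta}^\eta|z_{1-\eta}^\eta)\le(2-h)\eta$, contrary to Proposition \ref{last}.
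\end{proof}

\subsubsection{Step IV: The initial word and the mass distribution}
Fix $\eps$, take $c$ from Proposition \ref{conv}, and consider a $(\theta,c)$-regular system. The functions $J_N^0$ converge locally uniformly to a continuous function $J(x,r,z)$. Moreover $\int J(x,r,z)\,dx=1$ for all $r$ and $z$. We must show that $J>0$ at a map which comes from an actual cylinder.

Let $x_0=\min C$, a rational number. Choose a word $v_0$ with an even number of letters, empty if $x_0=0$, such that $\phi_{v_0}(0)=x_0$. Let $k_0$ exceed its length by one. With $q=q(v_0)$ and $z_0=\phi_{\bar v_0}(0)$,
\[
\phi_{v_0a}(y)=x_0+\frac1{q^2(a+z_0+y)} .
\]
Let $d_0=\max\cD-\min\cD$ and $G=q^2d_0$. For $\Lambda\subset\{1,\dots,n\}$ put
\[
\vartheta=\sum_{i\in\Lambda}b^{-i},\qquad B=\frac{b^n}{G(1+\vartheta)} .
\]
Then $x_0+1/(q^2B)=x_0+d_0b^{-n}(1+\vartheta)=(p+x_0)b^{-2n}$ for an integer $p$ with $2n$ digits in $\cD$. If $n\to\infty$, $\vartheta\to0$ and $a=B+O(1)$, it follows that
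\begin{equation}\label{start}
b^{2n}\phi_{v_0a}-p=\big(x_0+q^2d_0^2(B-a-z_0),\ -q^2d_0^2,\ 0\big)+o(1).
\end{equation}

We claim that the possible limits of $B$ modulo one are dense. Given $M,l\in\mathbb N$, choose distinct $\alpha_1,\dots,\alpha_M\in(1/3,1/2)$. Let $\Lambda$ consist of the numbers $\lfloor\alpha_in\rfloor$ and $n+l-\lfloor\alpha_in\rfloor$. Then
\[
GB=b^n(1-\vartheta+\vartheta^2)+o(1)=T+2Mb^{-l}+o(1),
\]
where $T$ is an integer divisible by a power of $b$ that tends to infinity. Fix $s\ge1$ with $b^{2s}\equiv b^s\pmod G$. Adjoin $n-s,n-2s,\dots,n-is$ to $\Lambda$, where $0\le i<G$. This changes $T$ by $-ib^s$ modulo $G$, and the rest by $o(1)$. So we can arrange that $G$ divides $T$. Then $B\to2Mb^{-l}/G$ modulo one, which proves the claim.

By \eqref{start} and the continuity of $J$, there are $a,n,p$ such that $g:=b^{2n}\phi_{v_0a}-p$ has $J(g)>0$. Fix this $g$. The measures $\lambda_N:=(\chi_N*g\nu_0)\,\mu$ have total mass $J_N^0(g)$. Hence they have a nonzero weak limit point $\lambda$, which is supported on $C\cap g(K)$.

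Let $\mathcal I$ be an open interval of length $b^{-m}$, with $m$ a large integer, and let $l$ be the largest index with $T_l\le m$. There are at least $b^{(\theta-2c)m}$ words in $\cB_1\cdots\cB_l$, and their sizes differ from $m$ by at most $2cm$. For $N\ge2m$, decompose $\lambda_N(\mathcal I)$ at level $m$ as in \eqref{split}. Only $O(b^{2cm})$ terms contribute. By Proposition \ref{conv}, each is at most $b^{\eps m}+\sum_{i\ge m}b^{-ci}$. Thus
\[
\lambda(\mathcal I)\ll b^{-(h-5\eps)m},
\]
and the mass distribution principle gives $\dimH(C\cap g(K))\ge h-5\eps$. The map $u\mapsto(p+u)b^{-2n}$ sends this set into $C\cap\phi_{v_0a}(K)$. This proves Theorem \ref{A}(ii). \qed

\section{Proofs of applications}

In the lower bounds we may assume $\sigma+\theta>1$. All block systems start at position $k_0+1$, so the initial word of Theorem \ref{A}(ii) puts every later coefficient at its intended position. If finitely many of the prescribed ranges of letters are empty, we put the letter $1$ there. The inequalities $q(u)q(v)\le q(uv)\le2q(u)q(v)$ imply
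\begin{equation}\label{press}
e^{k\mathrm P(\theta)}\le\sum_{v\in\mathbb N^k}q(v)^{-2\theta}\le4e^{k\mathrm P(\theta)}\qquad(1/2<\theta\le1).
\end{equation}

\subsection{Continued fractions with large coefficients}

\begin{lemma}\label{up}
\begin{enumerate}
\item[(i)] The set $\{x\in C\cap\mathbb I_2: n^{-1}\log q_n(x)\to\infty\}$ has Hausdorff dimension at most $\max\{\sigma-1/2,0\}$.
\item[(ii)] Under the hypotheses of Theorem \ref{B}, $\dimH(C\cap E_L\cap\mathbb I_2)\le\max\{\sigma+\theta-1,0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If either bound failed, Frostman's lemma would give a measure on the set which vanishes on all sets of dimension at most a slightly larger number. By Egorov's theorem there is a subset $F$ of positive measure on which each $a_n$ is bounded and the defining limits are uniform. In (ii) we may also assume that the restrictions on $a_{n_k}$ hold from a fixed index on. The letters in $\mathcal L_N$ are then at most $b^{o(N)}$. So $F$ is $\theta$-thin as soon as
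\begin{equation}\label{thin}
\sum_{v\in\mathcal L_N}q(v)^{-2\theta}\le b^{o(N)},
\end{equation}
and then Theorem \ref{A}(i) gives a contradiction.

In (i), the words of $\mathcal L_N$ have $o(N)$ letters. By \eqref{press}, condition \eqref{thin} holds for every $\theta\in(1/2,1]$.

For (ii), put $\Sigma(n)=\sum_{n_k\le n}\log s_k$. The hypothesis $\beta=0$, or $\xi=0$, gives $\Sigma(n)/n\to\alpha$. The case $\alpha=\infty$ therefore follows from (i), and the case $\alpha=0$ is trivial. Otherwise, consider the words occupying the positions in $(n,n']$, where $n'=O(N)$. Cut them at the $o(N)$ positions $n_k$. By \eqref{press} and (H2), their contribution to \eqref{thin} is at most
\[
\exp\big(\mathrm P(\theta)(n'-n)+(1-2\theta)(\Sigma(n')-\Sigma(n))+o(N)\big)=e^{o(N)} .
\]
There are $O(N^2)$ choices of $(n,n')$, so \eqref{thin} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The hypotheses give $E\subset\mathbb I_2$, so the upper bound follows from Lemma \ref{up}(ii).

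Suppose $\alpha<\infty$, and let $k$ be large. By \eqref{press} and dyadic pigeonholing, there are $Q\ge2^{k/2-2}$ and $\mathcal N\subset\mathbb N^k$ such that $Q\le q(v)<2Q$ on $\mathcal N$ and
\[
\log\#\mathcal N=2\theta\log Q+k\mathrm P(\theta)+O(\log\log Q).
\]
Between consecutive positions $n_j$, place as many blocks $\mathcal N$ as fit, followed by fewer than $k$ letters $1$. At position $n_j$, allow every integer in $(s_j,s_j+t_j]$. A word of this system with $n$ letters has
\[
\log q=(n/k)(\log Q+O(1))+\alpha n+o(n),
\]
and the logarithm of the number of such words is $(n/k)\log\#\mathcal N+\alpha n+o(n)$. Since $\mathrm P(\theta)+\alpha=2\theta\alpha$, the system is $(\theta,c)$-regular with $c\to0$ as $k\to\infty$.

If $\alpha=\infty$, use the blocks $(1,\dots,1,a)$ ending at position $n_j$, with $s_j<a\le s_j+t_j$. Up to that position, both $\log q$ and the logarithm of the number of words are asymptotic to $\Sigma(n_j)$. As $\xi=0$, the system is $(1/2,c)$-regular for every $c>0$.

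In both cases $\phi_v(K)\subset E$ for every word $v$ with $k_0$ letters, and Theorem \ref{A}(ii) gives the lower bound.
\end{proof}

\subsection{Divergent and bounded coefficients}

\begin{proof}[Proof of Theorem \ref{C}]
The upper bounds in (i) follow from Lemma \ref{up}(i). For the lower bound, choose an increasing concave function $f\to\infty$ with $f(n)=o(n)$ and $f(n)\ge\log\log\psi(n)$ for large $n$. At position $n$, allow all integers between $\exp(e^{f(n)})$ and $2\exp(e^{f(n)})$. Since $f(n+1)-f(n)\to0$, this system is $(1/2,c)$-regular for every $c>0$. Theorem \ref{A}(ii) completes the proof of (i). With $f(n)=n\log\tau$, the same system is $(1/2,c)$-regular when $\tau<1+c$, which gives (ii).

For (iii), let $\theta=\dimH F_\cA$. By Bowen's formula, the pressure of the alphabet $\cA$ vanishes at $\theta$. As in \eqref{press}, $1\le\sum_{v\in\cA^k}q(v)^{-2\theta}\le4$ for all $k$. So each of the countably many sets $\phi_v(F_\cA)$ satisfies \eqref{thin} and is $\theta$-thin. Choosing $\mathcal N\subset\cA^k$ as in the previous proof and taking every $\cB_l=\mathcal N$ gives the lower bound.
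\end{proof}

\subsection{The sum of coefficients}

\begin{proof}[Proof of Theorem \ref{D}]
First treat (i) with $r<1/2$, together with (ii). Put
\[
n_k=k^2,\qquad s_k=\varphi(k^2)-\varphi((k-1)^2),\qquad t_k=s_k/k .
\]
In both cases $\varphi(n)/\varphi(k^2)\to1$ uniformly for $k^2\le n<(k+1)^2$, so $E\subset S(\varphi)$. We have $\beta=0$, with $\alpha=0$ in the first case and $\alpha=c/2$ in the second. Theorem \ref{B} gives the lower bounds, and the upper bound $\sigma$ is trivial.

In case (ii), every $x\in S(\varphi)$ has $a_{k^2}(x)/s_k\to1$ and $\log a_n(x)=O(\sqrt n)$. So $x\in\mathbb I_2$, and $x$ lies in the set $E_L$ formed with the ranges $(s_k/2,3s_k/2]$. Lemma \ref{up}(ii) gives the upper bound.

Finally, let $\varphi(n)=\exp(n^r)$ with $r\ge1/2$, and put $u_n=\varphi(n)-\varphi(n-1)$. Allowing $u_n<a_n\le u_n+u_n/n$ gives a system which is $(1/2,c)$-regular for every $c>0$ and produces points of $S(\varphi)$. This proves the lower bound.

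Conversely, let $x\in S(\varphi)$ and $\eps>0$. For large $n$, the ratio $\varphi(n+\lfloor\eps\sqrt n\rfloor)/\varphi(n)$ stays above a constant greater than one. So each interval $(n,n+\eps\sqrt n]$ contains an index whose coefficient is at least $\exp(n^r/2)$. As $\eps$ is arbitrary, $n^{-r-1/2}\log q_n(x)\to\infty$. Since $\log a_{n+1}(x)=O(n^r)$, we have $x\in\mathbb I_2$, and Lemma \ref{up}(i) gives the upper bound.
\end{proof}

\end{document}
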